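\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,float}
\floatstyle{ruled}
\newfloat{algorithm}{tbp}{loa}
\floatname{algorithm}{Algorithm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand\Prob{\mathbf{Prob}}
\newcommand\Low{\mathit{Low}}
\newcommand\High{\mathit{High}}
\newcommand\Loose{\mathit{Loose}}
\newcommand\proc[1]{\textnormal{\textsc{#1}}}

\title{Analysis of Optimal Selection in the Worst Case:\\
Two Regimes, and the Failure of Yao's Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V_{k+1}(n)$ be the number of comparisons needed in the worst case to find
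the $(k+1)$st largest of $n$ keys. The classical lower bounds have the form
$n+k\lg(n/k)+O(k)$. The known algorithms exceed them by about $k\lg k$ for
fixed $k$, and by about $k\lg\lg(n/k)$ when $k$ is a small fraction of $n$.

We close both gaps, and they close from opposite sides. For every fixed
$\varepsilon>0$ and $(\lg\lg n)^{1+\varepsilon}\le k\le n/2$, a new partitioning
method gives $V_{k+1}(n)=n+k\lg(n/k)+O(k)$.
For $k\le(\lg\lg n)^{1-\varepsilon}$, a new adversary gives
$V_{k+1}(n)=n+k\lg n+O(k)$. A refinement of the adversary yields exact values.
For every fixed $k$ and all large $r$, we have $V_{k+1}(2^r)=2^r-k-1+kr$, so the
1969 algorithm of Hadian and Sobel is optimal at these sizes. It follows that
Frances Yao's hypothesis of 1974, that additional keys do not help in finding
a mediocre element, fails for every $k\ge10$.

\bigskip
\noindent\textbf{AMS subject classifications:} Primary: 68P10;
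secondary: 68Q17, 68W40.
\end{abstract}

\section{Selection, What Is Open?}

Wild, Nebel and Mahmoud~\cite{WNM} asked whether the partitioning method that
had just improved Quicksort would also save comparisons in selection. It does
not, and neither does the comparison-optimal dual-pivot method~\cite{Krenn}.
Behind such studies stands the question of how few comparisons \emph{any}
method can make. On random inputs the leading term is $n+\min\{k,n-k\}$, by work
of Floyd and Rivest~\cite{FR} and of Cunto and Munro~\cite{CM}. This paper is
about the worst case, which is much less well understood.

Let $V_{k+1}(n)$ be the least worst-case number of comparisons of a
deterministic algorithm that finds the $(k+1)$st largest of $n$ distinct keys.
Each of the $n-k-1$ keys below the answer must lose a comparison. The quantity
of interest is therefore the \emph{excess}
\[
   X_k(n) \;:=\; V_{k+1}(n)-(n-k-1).
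\]
With $\lg$ the binary logarithm, the two basic bounds are
\begin{equation}\label{eq:classic}
   k\lg\frac nk \;\le\; \lg\binom nk \;\le\; X_k(n)
   \;\le\; k\,\lceil \lg(n-k+1)\rceil .
\end{equation}
The lower bound is due to Fussenegger and Gabow~\cite{FG}, and the upper bound
to Hadian and Sobel~\cite{HS}; see also \cite[Section~5.3.3]{Knuth}. They differ
by roughly $\lg k!$, the cost of sorting the $k$ largest keys. We determine
when this cost has to be paid.

\section{Selection and Tournaments}

The algorithm of Hadian and Sobel plays a knockout tournament, removes the
winner, replays the winner's matches, and repeats. It was improved in various
ranges by Hyafil~\cite{Hyafil}, Yap~\cite{Yap}, and Ramanan and
Hyafil~\cite{RH}. The lower bound was refined by Kirkpatrick~\cite{K81} and by
Bent and John~\cite{BJ}, in each case by an amount that is $O(k)$. Exact formulas
are known for the three largest keys~\cite{Knuth,K81,K13}, and computer search
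has settled many cases with small $n$~\cite{Dorrer,Cremer}.

For large $k$, pivots do better than tournaments. Blum, Floyd, Pratt, Rivest
and Tarjan~\cite{BFPRT} showed that $O(n)$ comparisons suffice for every rank.
For the median, Sch\"onhage, Paterson and Pippenger~\cite{SPP} reached $3n+o(n)$,
and Dor and Zwick~\cite{DZ99} about $2.95n$. For a fixed fraction $k=\alpha n$
and large $n$, Dor and Zwick~\cite{DZ96} proved
\begin{equation}\label{eq:DZ}
   V_{k+1}(n)\;\le\;\Bigl(1+\alpha\lg\tfrac1\alpha
        +\alpha\lg\lg\tfrac1\alpha+O(\alpha)\Bigr)n ,
\end{equation}
which to our knowledge is still the best bound for small $\alpha$
(see~\cite{Dum}).

A hypothesis of Frances Yao~\cite{Yao} points to the lower end
of~\eqref{eq:classic}. Call a key \emph{$(k,m)$-mediocre} if at least $k$ keys are
larger and at least $m$ keys are smaller. The hypothesis says that finding such
a key takes $V_{k+1}(k+m+1)$ comparisons, however many keys are available.
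Sch\"onhage, Paterson and Pippenger showed by a pairing argument that it would
give the median in $2.5n+o(n)$ comparisons. Iterating that argument would give
$X_k(n)\le k\lg(n/k)+O(k)$ for all $k\le n/2$. Yao proved the hypothesis for
$k=1$. Dumitrescu~\cite{Dum} refuted its randomized analog and records the
deterministic question as open.

\section{Speculative Pivoting}
\label{sec:algorithm}

Our algorithm keeps the keys in a forest of binomial trees, the simplest of the
hyperpairs used in~\cite{SPP,DZ96}. A tree of height $0$ is a single key. To
\emph{link} two trees of height $r$, we compare their roots and make the loser a
child of the winner. This gives a tree of height $r+1$. To \emph{split} a tree,
we undo its last link. To \emph{trim} a tree to height $\rho$, we split the part
containing the root until its height is at most $\rho$. The trees that fall off
are called \emph{pieces}. We write $|F|$ for the number of keys in a forest~$F$.

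We may add \emph{dummy} keys. Each new dummy is by definition smaller than all
keys existing so far, so comparisons with dummies do not consult the input.

Removing the root of a tree of height $R$ takes $R$ splits, and these are wasted
if the root is not among the keys we want. Sorting the roots, exactly or
approximately, avoids the waste but is too expensive. Instead, we take a high
pivot and dismantle all trees above it in parallel, a few levels at a time.
If few keys exceed the pivot, none of this work is wasted. If many do, the
largest keys have been confined to a forest so small that the saving outweighs
the waste.

Fix $\varepsilon\in(0,1]$, $n\ge4$ and $k\le n/2$. The parameters are
\[
   D:=2\lceil\lg k\rceil+2,\qquad Q:=D^2+6\lg\lg(8n)+1,\qquad
   j_0:=\max\{Q,2^{e_0}\},
\]
where $e_0\ge32$ is an integer depending only on $\varepsilon$, chosen in
Section~\ref{sec:large}. A call that works with trees of height $R$ uses the
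depths
\[
   e_{i+1}:=\lceil 9e_i/8\rceil,\qquad d_i:=\min\{R,\lfloor 5e_i/4\rfloor\}
   \qquad(i\ge0).
\]
Note that
\begin{equation}\label{eq:gap}
   d_i-e_{i+1}\;\ge\; e_i/8-2\;>\;0\qquad\text{whenever } d_i<R .
\end{equation}

We need one subroutine. Given a forest $G$ of trees of height at most
$\rho\le R$, the operation $\proc{Bundle}(G,\rho)$ links trees of equal height
less than $\rho$ for as long as possible. Let $\rho':=\min\{\rho,R-D\}$. If trees
of height less than $\rho'$ remain, they hold fewer than $2^{\rho'}$ keys in
total. We complete them with dummies to $2^{\rho'}$ keys and link them into one
tree. Thus $\proc{Bundle}$ adds fewer than $2^{\rho'}$ dummies and leaves at most
\begin{equation}\label{eq:bundle}
   |G|\,2^{-\rho}+(\rho-\rho')+1
\end{equation}
trees, all of height at most $\rho$.

\begin{algorithm}
\caption{$\proc{Extract}(F,j)$ removes the $j$ largest keys from $F$, where
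$1\le j\le|F|$.}
\label{alg:extract}
\begin{enumerate}[itemsep=2pt,leftmargin=2em]
\item Let $W:=|F|$ and $R:=\lfloor\lg(W/j)\rfloor$. If $R<e_0$, split $F$ into
  single keys, remove the $j$ largest by linear-time selection, and return.
\item Split all trees higher than $R$ into trees of height $R$. Link lower trees
  of equal height for as long as possible. There are now
  $\lfloor W/2^R\rfloor\in[j,2j)$ trees of height $R$.
\item If $j\le j_0$, run $\proc{Bundle}(F,R)$ and play a balanced knockout
  tournament on the roots, without linking. Repeat $j$ times: trim the winner's
  tree to height $0$, remove the winner, link a new dummy and the pieces into a
  tree of the old height, and replay the tournament with its root. Then return.
\item Run $\proc{Partition}$. Let $m$ be the number of trees in $\High$.
\item If the outcome is \emph{complete}, remove the $m$ keys of $\High$.
  Otherwise call $\proc{Extract}(A,m)$ on the forest $A:=\High\cup\Loose$.
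\item Call $\proc{Extract}(F',j-m)$, where $F'$ consists of all remaining trees.
\end{enumerate}
\end{algorithm}

\begin{algorithm}
\caption{$\proc{Partition}$, with $F$, $j$ and $R$ as in
Algorithm~\ref{alg:extract}.}
\label{alg:partition}
\begin{enumerate}[itemsep=2pt,leftmargin=2em]
\item Let $g:=\lfloor j/2^{e_0}\rfloor$ and $u:=\lfloor j/8\rfloor$. Select as
  pivot $p$ the $g$th largest root among the trees of height $R$. Move the trees
  of height $R$ with root less than $p$ to a forest $\Low$.
\item Split all other trees until their heights are at most $R-e_0$. They form
  the forest $\Loose$. The forest $\High$ is empty.
\item For rounds $i=0,1,2,\dots$:
  \begin{enumerate}[itemsep=2pt]
  \item Run $\proc{Bundle}(\Loose,R-e_i)$.
  \item While $\Loose$ is not empty, take a tree from it and compare its root
    with $p$. If the root is less than $p$, move the tree to $\Low$. Otherwise
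    trim the tree to height $R-d_i$, move it to $\High$, and put the pieces into
    $\Loose$. As soon as $\High$ has $4u$ trees, return \emph{overflow}.
  \item If $d_i=R$, return \emph{complete}.
  \item If $\High$ has at least $u$ trees, return \emph{crowded}.
  \item Trim every tree of $\High$ to height $R-d_{i+1}$, and put the pieces into
    $\Loose$.
  \end{enumerate}
\end{enumerate}
\end{algorithm}

Algorithms~\ref{alg:extract} and~\ref{alg:partition} give the method in full. To
select, we call $\proc{Extract}(F,k)$ on the forest of $n$ single keys. We then
join the remaining trees into one by comparing roots in any order, and output
its root.

\section{Correctness and Growth}

\begin{lemma}\label{lem:correct}
$\proc{Extract}(F,j)$ removes the $j$ largest keys of $F$. During the call the
forest never has more than $(1+1/k)^{2j-1}|F|$ keys. In particular, all forests
have fewer than $8n$ keys.
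\end{lemma}

\begin{proof}
We use induction on $j$. Steps~1 and~3 are clearly correct, and they enlarge the
forest by at most $2^{R-D}\le W/k$ keys.

In $\proc{Partition}$, all keys of $\Low$ are less than $p$, and the $m$ roots of
$\High$ are at least $p$. Hence the $m$ largest keys of $\High\cup\Loose$ are the
$m$ largest keys of $F$. If the outcome is \emph{complete}, then $\Loose$ is empty
and $\High$ consists of single keys. These are all the keys that are at least
$p$, so $m\ge g\ge1$. In the other outcomes $m\ge u\ge1$. In all cases
$m\le4u\le j/2$, so the induction hypothesis applies to Steps~5 and~6.

The rounds call $\proc{Bundle}$ with distinct heights $\rho\le R$. Together they
add at most
\[
   \sum_{\rho\le R}2^{\min\{\rho,R-D\}}\;\le\;(D+2)\,2^{R-D}\;\le\; W/k
\]
dummies. By induction,
\begin{equation}\label{eq:growth}
   |F'|\;\le\;(1+1/k)^{2m}\,W,
\end{equation}
and Step~6 multiplies the size by at most $(1+1/k)^{2(j-m)-1}$.
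\end{proof}

\section{Main Results}

Our first result reaches the lower bound in~\eqref{eq:classic} for all but the
smallest ranks.

\begin{theorem}\label{thm:upper}
For every $\varepsilon\in(0,1]$ there is a constant $C_\varepsilon$ such that, for
$n\ge4$ and $1\le k\le n/2$,
\[
   V_{k+1}(n)\;\le\; n+k\lg\frac nk
      +C_\varepsilon\bigl(k+(\lg\lg n)^{1+\varepsilon}\bigr).
\]
\end{theorem}

In particular, the term $\alpha\lg\lg(1/\alpha)$ can be deleted
from~\eqref{eq:DZ}. The dependence on $\lg\lg n$ cannot be deleted from
Theorem~\ref{thm:upper}, as the next result shows.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c$ such that, for $n\ge4$ and $1\le k\le n/2$,
\[
   V_{k+1}(n)\;\ge\; n+k\lg\frac nk
      +\min\Bigl\{k\lg k,\ \frac{\lg\lg n}{5\lg(k+1)}\Bigr\}-ck .
\]
\end{theorem}

Together with~\eqref{eq:classic}, the two theorems locate a change of regime at
$k=(\lg\lg n)^{1+o(1)}$.

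\begin{corollary}\label{cor:regimes}
For every fixed $\varepsilon\in(0,1)$, uniformly in $k$ and $n$,
\[
   V_{k+1}(n)\;=\;
   \begin{cases}
     n+k\lg n+O(k), & \text{for } 1\le k\le(\lg\lg n)^{1-\varepsilon};\\[2pt]
     n+k\lg(n/k)+O(k), & \text{for } (\lg\lg n)^{1+\varepsilon}\le k\le n/2 .
   \end{cases}
\]
\end{corollary}

In a smaller range, which contains every fixed $k$, the error in the lower bound
tends to zero.

\begin{theorem}\label{thm:exact}
As $n\to\infty$, uniformly for $1\le k\le(\lg\lg n)^{1/5}$,
\[
   V_{k+1}(n)\;\ge\; n-k-1+k\lg n-o(1).
\]
Consequently, for every fixed $k$, all sufficiently large integers $r$, and
$2^{r-1/(2k)}\le n\le2^r$,
\[
   V_{k+1}(n)\;=\;n-k-1+kr .
\]
\end{theorem}

The second statement follows from the first, from~\eqref{eq:classic}, and from
integrality.

\begin{corollary}\label{cor:yao}
For every $k\ge10$ there is an $m$ such that a $(k,m)$-mediocre element can be
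found among $2k+m+1$ keys with fewer than $V_{k+1}(k+m+1)$ comparisons. Thus
Yao's hypothesis is false.
\end{corollary}

\section{Organization}

Section~\ref{sec:prelim} fixes notation and gives the two counting lemmas on
which the proofs rest. Section~\ref{sec:toll} bounds the cost of one partitioning
step, and Section~\ref{sec:large} solves the resulting recurrence, which proves
Theorem~\ref{thm:upper}. Section~\ref{sec:small} contains the lower bounds and
can be read independently of the algorithm. Its first two subsections develop
the two phases of the adversary, and the other three prove
Theorem~\ref{thm:lower}, Theorem~\ref{thm:exact} and Corollary~\ref{cor:yao}.
Section~\ref{sec:conclusion} summarizes the results. Two technical lemmas are
proved in the appendices.

\section{Preliminaries and Notation}
\label{sec:prelim}

Throughout, $L:=\lg\lg n$. The larger key in a comparison \emph{wins}. We use
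from~\cite{BFPRT} that the $j$ largest of $W$ keys, and the $j$th largest itself,
can be found with $O(W)$ comparisons.

For the algorithm we count edges, as in~\cite{SPP}. The \emph{cost} of a call is
its number of splits plus its number of comparisons other than links.

\begin{lemma}\label{lem:cost}
The excess $X_k(n)$ is at most the worst-case cost of the initial call
$\proc{Extract}(F,k)$.
\end{lemma}

\begin{proof}
Each link or final joining comparison that consults the input creates an edge
between two input keys. Edges disappear only through splits, and the final tree
has at most $n-k-1$ such edges.
\end{proof}

For the lower bounds we fix an optimal decision tree and write $X=X_k(n)$. We may
assume that both answers are possible at every inner node, so an adversary never
has to check consistency. We may also assume
\begin{equation}\label{eq:budget}
   X\;\le\;k\lg n,
\end{equation}
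since otherwise both lower bounds hold. A \emph{position} is a node of the
decision tree together with the comparisons leading to it. A key is \emph{above}
another if a chain of wins leads from the first to the second. An \emph{up-set}
contains all keys above its members, and a \emph{$k$-up-set} is an up-set with $k$
members. Every smaller up-set extends to a $k$-up-set.

The next lemma is the usual count of crucial comparisons~\cite{Knuth}, in the form
we need.

\begin{lemma}\label{lem:surplus}
\begin{enumerate}[label=\textup{(\alph*)},itemsep=0pt]
\item At a leaf there is exactly one $k$-up-set $S$. Every key outside $S$, except
  the output, has lost to a key outside $S$. In particular, at most $k+1$ keys
  are unbeaten.
\item At any position, let $S$ be a $k$-up-set and let $E$ be a set of comparisons
  won by members of $S$. Let $Y$ be a set of keys that have each lost at least
  twice, but in no comparison of $E$. Then $X\ge|E|+|Y|$.
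\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $S$ be a $k$-up-set. Any maximal key of its complement is the $(k+1)$st
largest in some consistent order, so it is the output. Hence the complement
consists of the output and the keys below it.

(b) Continue to a leaf along a consistent order with $S$ on top. For each of the
$n-k-1$ keys below the output, mark one of its losses to a key outside $S$. No
comparison of $E$ is marked, and each key of $Y$ has an unmarked loss that is not
in $E$.
\end{proof}

\section{Analysis of Speculative Partitioning}
\label{sec:toll}

Consider a call of $\proc{Extract}$ that reaches Step~4, so that $j>j_0$ and
$R\ge e_0$. Let its \emph{toll} $T$ be the cost of Steps~2 and~4.

\begin{lemma}\label{lem:toll}
There is an absolute constant $c_0$, independent of $e_0$, with the following
properties. If the outcome is \emph{complete}, then $m\ge j/2^{e_0+1}$ and
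\[
   T\;\le\;c_0j+m\lg(W/j).
\]
Otherwise $m\ge j/16$ and
\[
   T\;\le\;c_0j+m\lg\bigl(W/|A|\bigr)-\bigl(\tfrac3{16}e_0-2\bigr)m .
\]
\end{lemma}

\begin{proof}
The bounds on $m$ follow from $m\ge g$ and $m\ge u$, respectively. We divide $T$
into an overhead and charges to the roots of $\High$.

\emph{Overhead.} Step~2 of $\proc{Extract}$ makes fewer than $2j$ splits. Step~1 of
$\proc{Partition}$ costs $O(j)$. Fewer than
$(g+1)2^R\le2j\,2^{R-e_0}$ keys are then outside $\Low$, so Step~2 of
$\proc{Partition}$ makes at most $2j$ splits.

We also count as overhead one comparison with $p$ for each tree left by
$\proc{Bundle}$. The first term of~\eqref{eq:bundle} is at most $2j$ in round~$0$.
At the start of round $i+1$, at most $u\,2^{R-d_i}$ keys are outside $\Low$.
By~\eqref{eq:gap}, the first term is then at most $u\,2^{2-e_i/8}$, and these
bounds sum to at most $j$ because $e_i\ge32+i$. The second terms of
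\eqref{eq:bundle} are $\max\{0,D-e_i\}$ and sum to at most $D^2$. Round $i$ takes
place only if $(9/8)^i\le e_i\le R\le\lg(8n)$, so there are at most
$6\lg\lg(8n)+1$ rounds. The second and third terms therefore total at most
$Q\le j$. The whole overhead is at most $c_0j$ for an absolute constant~$c_0$.

\emph{Charges.} Let $I$ be the last round. A tree entering $\High$ in round $i$ has
height at most $R-e_i$ before it is trimmed. We charge its root for the at most
$d_i-e_i$ splits, for the comparisons of the resulting pieces with $p$, and for
the at most $d_I-d_i$ later splits in Step~3(e). This accounts for the rest of
$T$. Since $d_i\le5e_i/4$, the charge is at most
\begin{equation}\label{eq:charge}
   2(d_i-e_i)+(d_I-d_i)\;\le\;d_I-\tfrac34e_i .
\end{equation}

If the outcome is \emph{complete}, each charge is at most $R\le\lg(W/j)$.

If it is \emph{crowded}, then $|A|\le m2^{R-d_I}\le W2^{-d_I}$. By
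\eqref{eq:charge}, each charge is at most $\lg(W/|A|)-\frac34e_0$.

If it is \emph{overflow}, then $m=4u$. Fewer than $m/4$ roots entered before
round $I$, and each of them is charged at most $5e_I/4$. Each of the others is
charged at most $2(d_I-e_I)\le e_I/2$. So the charges sum to at most
$\frac{13}{16}me_I$. At the start of round $I$, at most $2j\,2^{R-e_I}$ keys are
outside $\Low$, and $\proc{Bundle}$ adds fewer than $2^{R-e_I}$. Hence
$|A|\le3j\,2^{R-e_I}$, and $\lg(W/|A|)\ge e_I-2$. The claim follows from
$e_I\ge e_0$.
\end{proof}

\section{Analysis for Large Ranks}
\label{sec:large}

Let $\kappa:=1/\varepsilon\ge1$ and $K:=Q^{1+\varepsilon}$. For a constant $C$ to be
chosen, define the \emph{price} of one extracted key as
\[
   \pi(W,j)\;:=\;\lg\frac Wj+\kappa\lg\Bigl(1+\frac Kj\Bigr)+C .
\]
For $j'\le j$ we have
\begin{equation}\label{eq:price}
   \pi(W',j')\;\le\;\pi(W,j)+\lg\frac{W'}W+2\kappa\lg\frac j{j'} .
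\end{equation}

\begin{proposition}\label{prop:extract}
For suitable $e_0$ and $C$, depending only on $\varepsilon$, every call
$\proc{Extract}(F,j)$ with $|F|=W$ costs at most $j\,\pi(W,j)+Q$.
\end{proposition}

\begin{proof}
Choose $e_0\ge32$ such that $\frac3{16}e_0-2\ge16c_0+16+14\kappa$. The constant $C$
will be large in terms of $e_0$ and $\kappa$. We use induction on $j$.

If the call returns in Step~1, then $W<2^{e_0}j$, and the cost is $O(W)\le Cj$.

If it returns in Step~3, the tournament has $q\le2j+Q\le3j_0$ players. The cost is
at most
\[
   2j+q+j\bigl(R+\lceil\lg q\rceil\bigr)
   \;\le\; j\bigl(\lg(W/j)+\lg j_0+7\bigr)+Q .
\]
Either $\lg j_0=e_0$, or else $j\le j_0=Q$ and $\kappa\lg(1+K/j)\ge\lg j_0$. So
$C\ge e_0+7$ suffices.

Now suppose the call reaches Step~4. By~\eqref{eq:growth} and $j\le k$, we have
$(j-m)\lg(|F'|/W)\le3m$. Also $(j-m)\lg\frac j{j-m}\le\frac32m$. By induction
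and~\eqref{eq:price}, Step~6 costs at most
\[
   (j-m)\,\pi(W,j)+6\kappa m+Q .
\]
It remains to show that the steps before it cost at most
$m\,\pi(W,j)-6\kappa m$.

If the outcome is \emph{complete}, Step~5 is free. The required bound follows from
Lemma~\ref{lem:toll} once $C\ge c_02^{e_0+1}+6\kappa$.

Otherwise $Q\le j\le16m$. By induction and~\eqref{eq:price}, Step~5 costs at most
\[
   m\,\pi(W,j)-m\lg\bigl(W/|A|\bigr)+8\kappa m+16m .
\]
When we add the bound of Lemma~\ref{lem:toll}, the logarithms cancel. What remains
is at most
\[
   m\,\pi(W,j)+\bigl(16c_0+16+8\kappa-\tfrac3{16}e_0+2\bigr)m
   \;\le\;m\,\pi(W,j)-6\kappa m . \qedhere
\]
\end{proof}

By Lemma~\ref{lem:cost} and the inequality $k\lg(1+K/k)\le2K$, we obtain
\[
   X_k(n)\;\le\;k\lg\frac nk+Ck+(2\kappa+1)K .
\]
Finally, $K=O\bigl(\lg^4(2k)+L^{1+\varepsilon}\bigr)=O(k+L^{1+\varepsilon})$. This
proves Theorem~\ref{thm:upper}. \qed

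\section{Analysis for Small Ranks}
\label{sec:small}

The adversary works in two phases. In the first, it lets a few keys acquire large
trees of defeated keys. In the second, it shows that the algorithm can take these
trees apart only by sorting their roots, or by comparing the roots very often.

\subsection{Growing Large Trees}

Every key is \emph{light}, \emph{heavy} or \emph{dead}. It has a weight $w(x)$ and
a rooted tree $T(x)$. Initially all keys are light, $w(x)=1$ and $T(x)=\{x\}$.
Light keys will always be unbeaten. All our adversaries obey two rules.

\begin{enumerate}[label=(R\arabic*),itemsep=0pt,leftmargin=3em]
\item Of two light keys, the one of larger weight wins. It adds the loser's weight
  to its own and attaches the loser's tree below itself. The loser dies.
\item A dead key loses to any light or heavy key.
\end{enumerate}

Ties in (R1), and comparisons of two dead keys during the first phase, are decided
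by the indices of the keys. Trees change only through (R1). The only other way in
which the weight of a light key may change is a \emph{doubling} when it beats a
heavy key; this occurs in Subsection~\ref{sec:exact} only. Thus a light key $x$ has
at least $\lg w(x)$ wins over its children and over heavy keys. We call the wins
of these two kinds that a key obtains while light its \emph{early wins}.

A node of a tree, other than the root, is \emph{spoiled} if it has lost at least
twice. A tree is \emph{$f$-balanced} if, for every node $y$ and every set $Z$ of
proper descendants of $y$, deleting the subtrees rooted in $Z$ leaves at least
$2^{-|Z|-f}|T(y)|$ nodes of $T(y)$. Taking for $Z$ the children of $y$, we see that
\begin{equation}\label{eq:children}
   \text{$y$ has at least $\lg|T(y)|-f$ children.}
\end{equation}

\begin{lemma}\label{lem:balance}
Let $x$ be light, and suppose the nodes of $T(x)$ have undergone at most $f$
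doublings in total. Then $T(x)$ is $f$-balanced, and $|T(x)|\ge2^{-f}w(x)$.
\end{lemma}

The proof is in Appendix~\ref{app:balance}. We say that a position has a
\emph{$\theta$-reserve} if all light weights are less than $2\theta$ and their sum is
at least $10k\theta$. From a reserve, the adversary can produce new candidates
for the top $k$.

\begin{lemma}\label{lem:reserve}
Consider a position with a $\theta$-reserve and an up-set $U$ of at most $k$ heavy
keys. Declare all other heavy keys dead. The adversary can reach a position in
which $k-|U|$ light keys have become heavy and the heavy keys form a $k$-up-set.
Comparisons between heavy keys may be answered arbitrarily on the way.

Let $J$ be the number of light keys beaten by heavy keys on the way. Then each new
heavy key has weight at least $\theta2^{-J/(2k)}$. The light weights stay below
$2\theta$, and their sum drops by at most $6k\theta$.
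\end{lemma}

\begin{proof}
A heavy key beats a light key, which then dies. Whenever a light key has weight at
least $\theta2^{-J/(2k)}$, for the current value of $J$, it becomes heavy. We stop
as soon as there are $k$ heavy keys.

At each comparison all light weights are below the current threshold, so they stay
below $2\theta$. The new heavy keys take away weight at most $2k\theta$. The light
keys beaten by heavy keys take away at most
$\sum_{i\ge0}\theta2^{-i/(2k)}\le4k\theta$. Weight at least $4k\theta$ remains, so
there are always more than $2k\ge k+1$ unbeaten keys. By
Lemma~\ref{lem:surplus}(a), the algorithm cannot finish before we stop.
\end{proof}

The mere possibility of this continuation restricts the algorithm. Put
\[
   \beta\;:=\;k\lg(n/\theta).
\]

\begin{lemma}\label{lem:threat}
The following hold at a position with a $\theta$-reserve.
\begin{enumerate}[label=\textup{(\alph*)},itemsep=0pt]
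\item The trees of the heavy keys contain at most $\beta$ spoiled nodes in total.
\item Suppose the heavy keys form an up-set and each has at least $\lg\theta$ early
  wins. Then a heavy key with fewer than $k$ keys above it has won at most $\beta$
  comparisons since becoming heavy.
\end{enumerate}
\end{lemma}

\begin{proof}
In Lemma~\ref{lem:reserve}, let $E$ consist of the early wins of the new heavy keys
and the $J$ wins of heavy keys over light keys. Then $|E|\ge(k-|U|)\lg\theta$.

For (a), take $U=\emptyset$ and let $Y$ be the set of spoiled nodes in question. A
loser in $E$ is either a child of a new heavy key or a key without a parent, so it
is not in $Y$. Lemma~\ref{lem:surplus}(b) and~\eqref{eq:budget} give
$k\lg n\ge k\lg\theta+|Y|$.

For (b), let $U$ consist of the given key and the keys above it. Add to $E$ the
early wins of $U$ and the wins in question, and argue in the same way with
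$Y=\emptyset$.
\end{proof}

\subsection{Forcing the Order}

The second phase begins by declaring all light keys dead. Suppose that the heavy
keys then form an up-set with at least $k$ members. From now on, heavy keys beat
dead keys, and comparisons between heavy keys are answered arbitrarily. A heavy key
dies as soon as at least $k$ keys are above it. The heavy keys remain an up-set
with at least $k$ members, so they contain the $k$-up-set of the leaf that is
reached. The adversary is still free to decide comparisons between dead keys, and
the next lemma uses this freedom.

\begin{lemma}\label{lem:order}
There is a deterministic rule for comparisons between dead keys with the following
property. Let $\Lambda\ge1$, and suppose that at the start of the second phase the
tree of each heavy key is $\Lambda$-balanced, has at least $n2^{-\Lambda}$ nodes,
and has at most $\Lambda$ spoiled nodes. Suppose a leaf is reached after at most
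$B$ further comparisons involving heavy keys, and that
\begin{equation}\label{eq:room}
   2\Delta\,(k+1)^{2B+2}\;<\;\lg n,
   \qquad\text{where }\ \Delta:=3\Lambda+k\lg(2k\lg n).
\end{equation}
Then the $k$-up-set of that leaf is a chain.
\end{lemma}

\begin{proof}
Call a heavy key \emph{settled} if it, and every key above it, is comparable with
all heavy keys. The settled keys form a chain above all unsettled heavy keys, and
the set of unsettled heavy keys only shrinks. If this set is not empty, it has at
least two maximal elements, since a unique maximal element would be settled. Let
$s(a)$ be the current number of spoiled nodes in $T(a)$. For a node $y$, let
$\nu(y)$ be the number of nodes left in $T(y)$ after deleting the subtrees of its
spoiled proper descendants.

\emph{The rule.} Suppose there are $j\le k-2$ settled keys, and let $b$ be a maximal
unsettled key. Starting from $y_0=b$, let $y_{i+1}$ be an unspoiled child of $y_i$
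with largest $\nu$. If the path reaches $y_{k-j-1}$, put
\[
   S_b\;:=\;\{\text{settled keys}\}\cup\{y_0,\dots,y_{k-j-1}\}.
\]
This is a $k$-up-set, because an unspoiled node has lost only to its parent. The
comparisons involving heavy keys divide the second phase into \emph{periods}. At
the start of each period the adversary forms one such set $S_b$. Throughout the
period, members of $S_b$ beat nonmembers, so $S_b$ remains an up-set. All remaining
choices are made by index, and so are all answers in a period for which $S_b$ is
not defined.

Assume now that the $k$-up-set $S$ of the leaf contains two incomparable keys. Both
are heavy and unsettled throughout the phase. The settled keys are above them and
hence lie in $S$, so $j\le k-2$ at all times.

\emph{Claim.} Let $b$ be a maximal unsettled key with $s(b)+\Delta<\lg n$. Then $S_b$
is defined. Moreover, at the current position and at any later one where $S_b$ is
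still an up-set, the numbers $s'(a)$ of spoiled nodes satisfy
\begin{equation}\label{eq:claim}
   s'(a)\;\le\;k\bigl(s(b)+\Delta\bigr)\qquad\text{for all unsettled } a\ne b .
\end{equation}

To see this, note that $\nu(b)\ge n2^{-2\Lambda-s(b)}$ by balance. Each $y_i$ has
fewer than $k$ keys above it, so it has at most $X\le k\lg n$ children by
Lemma~\ref{lem:surplus}(b). If $\nu(y_i)\ge2$, then $y_{i+1}$ exists and
\[
   \nu(y_{i+1})\;\ge\;\frac{\nu(y_i)-1}{k\lg n}\;\ge\;\frac{\nu(y_i)}{2k\lg n}.
\]
By induction, $\lg\nu(y_i)\ge\lg n-s(b)-\Delta+\Lambda\ge1$ along the whole path, so
$S_b$ is defined. By~\eqref{eq:children}, each member of $S_b$, settled or not, has
at least $\lg n-s(b)-\Delta$ children. None of these children lies in $T(a)$. Apply
Lemma~\ref{lem:surplus}(b) to $S_b$, with $E$ the wins that created these tree
edges and $Y$ the spoiled nodes of $T(a)$. We get
\[
   k\lg n\;\ge\;X\;\ge\;k\bigl(\lg n-s(b)-\Delta\bigr)+s'(a),
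\]
which is~\eqref{eq:claim}.

\emph{Growth in one period.} Let $\sigma$ be $\Delta$ plus the largest $s(a)$ over
the unsettled keys $a$. Consider a period that starts with
$(k+1)^2\sigma<\lg n$. At its end, \eqref{eq:claim} gives $s'(a)\le k\sigma$ for all
unsettled $a\ne b$. Apply the claim once more, at the end of the period, to a
second maximal unsettled key. This gives $s'(b)\le k(k+1)\sigma$. The comparison
that follows the period spoils at most one more node. The new value of $\sigma$ is
therefore at most
\[
   k(k+1)\sigma+1+\Delta\;\le\;(k+1)^2\sigma .
\]

Initially $\sigma\le2\Delta$, and there are at most $B+1$ periods. By
\eqref{eq:room} and induction, $\sigma<\lg n$ at the leaf. Now take an unsettled
$a\in S$. It has at least $\lg n-2\Lambda$ children. They are dead and so lie
outside $S$. By Lemma~\ref{lem:surplus}(a), all but at most one of them have also
lost to a key outside $S$, and are spoiled. Hence
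$\sigma\ge\lg n-2\Lambda-1+\Delta\ge\lg n$, a contradiction.
\end{proof}

\subsection{The Threshold}

We prove Theorem~\ref{thm:lower}. If $k>L$, or if $n$ is bounded, it follows
from~\eqref{eq:classic}. So let $k\le L$ and let $n$ be large. Put
$\theta:=n/(16k)$, so that $\beta=k\lg(16k)$.

The first phase is Lemma~\ref{lem:reserve}, applied at the initial position with
$U=\emptyset$. The second phase follows Lemma~\ref{lem:order}. Label the heavy keys
$1,\dots,k$ in order of appearance. In both phases, answer each comparison between
heavy keys so that at least half of the remaining orders of the $k$ labels stay
consistent. These $k$ keys form the $k$-up-set of the leaf.

Let $B$ be the number of comparisons in the whole run that involve a heavy key, and
let $B'$ be the number that involve two. Then $B\ge B'+J$. All $B$ comparisons are
won by heavy keys, which also have at least $k\lg\theta-J/2$ early wins. By
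Lemma~\ref{lem:surplus}(b),
\begin{equation}\label{eq:crude}
   X\;\ge\;k\lg\theta-J/2+B\;\ge\;k\lg\frac nk-4k+\max\{B/2,\,B'\}.
\end{equation}
In particular $J\le B\le2\beta$, by~\eqref{eq:budget}.

No doublings occur, so by Lemma~\ref{lem:balance} the heavy trees are $0$-balanced.
Each has at least $\theta2^{-J/(2k)}\ge n/(16k)^2$ nodes. At the end of the first
phase the light weight is still at least $16k\theta-6k\theta$, so
Lemma~\ref{lem:threat}(a) applies. The hypotheses of Lemma~\ref{lem:order} on the
trees thus hold with $\Lambda=2\beta$. Then $\Delta=O(k^2L)$, and so
$2\Delta<(k+1)^2\,2^{L/5}$ for large~$n$.

If $(2B+4)\lg(k+1)\le\frac45L$, then~\eqref{eq:room} holds, because $\lg n=2^L$. The
heavy keys end up in a chain. As they form an up-set, the chain results from
comparisons among them, and so $B'\ge\lg k!\ge k\lg k-2k$. Otherwise
$B/2>L/(5\lg(k+1))-1$. In both cases~\eqref{eq:crude} gives
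Theorem~\ref{thm:lower}. \qed

\subsection{Exact Values}
\label{sec:exact}

The preceding adversary loses $O(k)$ because it commits to the first $k$ heavy
keys. To prove Theorem~\ref{thm:exact}, we let almost all of the weight pass to
heavy keys. We then count leaves according to a hidden choice of the top keys, in
the spirit of Fussenegger and Gabow~\cite{FG} and of Bent and John~\cite{BJ}.

Let $k\le L^{1/5}$, let $n$ be large, and put
\[
   \delta:=L^{-3/4},\qquad\theta:=\delta n,\qquad\beta=k\lg(1/\delta),
   \qquad N:=4/\delta .
\]
Call a comparison \emph{open} if it is between two heavy keys, or between a heavy
key and a light key. We add two rules to (R1) and (R2).

\begin{enumerate}[label=(R\arabic*),start=3,itemsep=0pt,leftmargin=3em]
\item An open comparison may go either way. The winner's weight is doubled. If one
  of the two keys is light, the loser dies.
\item After each comparison, a light key of weight at least $\theta$ becomes heavy.
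  A heavy key dies if a dead key is above it, or if at least $k$ keys are above it.
\end{enumerate}

Light keys remain unbeaten, and the heavy keys form an up-set. Every key $x$ has at
least $\lg w(x)$ wins. The first phase ends as soon as the total light weight is
less than $12k\theta$. One comparison lowers this total by less than $2\theta$. So
every position of the first phase, including the last, has a $\theta$-reserve, and
none is a leaf. If there are then at least $k$ heavy keys, the second phase follows
Lemma~\ref{lem:order}, with (R3) still in force. Otherwise we continue to a leaf in
any fixed way, with no further open comparisons.

These rules define a subtree $\mathcal T$ of the decision tree, which branches
exactly at the open comparisons. If $b(v)$ is the number of open comparisons
leading to the position $v$, then
\begin{equation}\label{eq:kraft}
   \sum_{\text{leaves $v$ of }\mathcal T}2^{-b(v)}\;=\;1 .
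\end{equation}

\begin{lemma}\label{lem:chain}
If the first phase ends with at least $k$ heavy keys, then the $k$-up-set of the
leaf is a chain.
\end{lemma}

\begin{proof}
Let $P$ keys become heavy, and let there be $f$ doublings of light keys. Each such
doubling kills a heavy key, so $f\le P$. By Lemma~\ref{lem:balance}, a key that
becomes heavy with at most one doubling in its tree has a tree of at least
$\theta/2$ nodes. These trees are disjoint, so $P\le2/\delta+f/2$. Hence
$f\le P\le N$. By Lemmas~\ref{lem:balance} and~\ref{lem:threat}(a), the hypotheses
of Lemma~\ref{lem:order} on the trees hold with $\Lambda=N+\beta$.

In the second phase, each heavy key lies in a $k$-up-set of heavy keys, whose
members have at least $k\lg\theta$ early wins in total. By
Lemma~\ref{lem:surplus}(b) and~\eqref{eq:budget}, it wins at most $\beta$
comparisons while heavy. Every comparison of this phase that involves a heavy key
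is won by one, so we may take $B=N\beta$. The logarithm of the left side
of~\eqref{eq:room} is $O(L^{19/20}\lg^2L)$, which is less than $L$ for large $n$.
\end{proof}

We now choose a random path in $\mathcal T$. Place \emph{tokens} $1,\dots,k$ on the
keys, independently and uniformly. In (R1), the winner takes over the loser's
tokens; otherwise tokens do not move. An open comparison is won by the key holding
the lowest-numbered token. If neither key holds a token, a fair coin decides.

A \emph{collision} occurs if two tokens start on the same key, or if two token
holders are compared and at least one of them is light. Call the run \emph{good} if
there is no collision and no token is on a light key at the end of the first phase.

As long as there is no collision, the current holder of a token has lost only to
heavy holders of lower-numbered tokens. So (R3) and (R4) never kill it. At the end
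of a good run, the tokens are therefore on $k$ distinct heavy keys, which form an
up-set.

\begin{lemma}\label{lem:tokens}
\begin{enumerate}[label=\textup{(\alph*)},itemsep=0pt]
\item The run is good with probability at least $1-k^2\delta(\beta+16)$.
\item For a leaf $v$ and keys $z_1,\dots,z_k$, the probability of a good run that
  ends in $v$ with token $i$ on $z_i$, for every $i$, is at most
  $2^{-b(v)}\prod_{i=1}^k\bigl(w(z_i)/n\bigr)$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:tokens}. Consider a leaf $v$ that some good run
reaches. The holders form its unique $k$-up-set. This set is a chain by
Lemma~\ref{lem:chain}, and the tokens lie on it in numerical order. So $v$
determines the whole sequence $z_1,\dots,z_k$; this is where we gain the factor
$k!$. Lemma~\ref{lem:surplus}(b) gives $\prod_iw(z_i)\le2^X$. Summing over the
leaves with~\eqref{eq:kraft}, we obtain
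\[
   1-k^2\delta(\beta+16)\;\le\;\Prob(\text{the run is good})\;\le\;2^X/n^k .
\]
Since $k^2\delta(\beta+16)=O(L^{-3/20}\lg L)$ tends to $0$, we have
$X\ge k\lg n-o(1)$. This proves Theorem~\ref{thm:exact}. \qed

\subsection{Yao's Hypothesis}

We use the pairing argument of~\cite{SPP}; see also~\cite{Dum}. Compare $k+t$
disjoint pairs of keys and select the $(k+1)$st largest winner. It has at least $k$
keys above it and at least $2t-1$ below it. So a $(k,2t-1)$-mediocre element can be
found among $2k+2t$ keys with $k+t+V_{k+1}(k+t)$ comparisons.

Fix $k\ge10$, and suppose that this number is never less than $V_{k+1}(k+2t)$. In
terms of the excess, this says
\[
   X_k(k+2t)\;\le\;X_k(k+t)+k\qquad\text{for all } t\ge1 .
\]
By symmetry $V_{k+1}(k+4)=V_4(k+4)$, so~\eqref{eq:classic} gives
\[
   X_k(k+4)\;\le\;k+3\lceil\lg(k+2)\rceil-3\;\le\;2k-1 .
\]
Hence $X_k(k+2^r)\le kr-1$ for all $r\ge2$. For large $r$ this contradicts
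Theorem~\ref{thm:exact}, which proves Corollary~\ref{cor:yao}. \qed

\begin{remark}
A single counterexample with $k=2$ can also be read off from published exact
values, although we have not seen this noted. Kirkpatrick~\cite{K81} (see
also~\cite{Knuth}) gives
$V_3(n)=n+\lceil\lg\frac{n-1}{2.5}\rceil+\lceil\lg\frac{n-1}4\rceil$ for $n\ge50$,
so $V_3(82)=93$. He also gives $V_3(42)=50$~\cite{K13}. Pairing then finds a
$(2,79)$-mediocre element with $92$ comparisons. Our proofs do not use these
values.
\end{remark}

\section{Conclusion}
\label{sec:conclusion}

Table~\ref{tab:results} compares the new bounds with the earlier ones. The
worst-case complexity of selection is now known to within $O(k)$ comparisons for
all ranks outside a window around $k=\lg\lg n$. Below the window, selection costs
as much as finding the $k$ largest keys in order. Above it, the cost of sorting
them can be avoided.

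\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
\toprule
\textbf{Range} & \textbf{Earlier lower} & \textbf{Earlier upper}
  & \textbf{This paper}\\
\midrule
$k$ fixed, $n=2^r$ large & $k\lg(n/k)$ & $k\lg n$ & exactly $k\lg n$\\
$k\le L^{1-\varepsilon}$ & $k\lg(n/k)$ & $k\lg n$ & $k\lg n+O(k)$\\
$L^{1+\varepsilon}\le k\le n/2$ & $k\lg(n/k)$
  & $k\lg(n/k)+k\lg\lg(n/k)$\,$^\dagger$ & $k\lg(n/k)+O(k)$\\
\bottomrule
\end{tabular}
\caption{Bounds on the excess $X_k(n)$, with $L=\lg\lg n$. Earlier bounds are given
up to $O(k)$. The bound marked $\dagger$ is stated in~\cite{DZ96} for
$k=\alpha n$.}
\label{tab:results}
\end{table}

Both proofs explain the threshold in the same way. An algorithm that dismantles
several trees without knowing the order of their roots must check from time to time
that the top keys do not all lie in one of them. Between two checks, the depth of
dismantling can grow only by a factor that is bounded in terms of $k$. Reaching
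depth $\lg n$ therefore takes about $\lg\lg n$ checks, up to a factor $\lg k$. The
checks are shared among the trees, so they pay off only when there are enough
trees.

Several questions remain. We have not determined the excess to within $O(k)$ inside
the window. For fixed $k$, we do not know the exact value when $n$ is far from a
power of two. The constant $C_\varepsilon$ is large, so the algorithm is not meant
for practical use, and it does not improve the leading constant for the median.

\appendix
\section*{Appendix}

\section{Proof of Lemma~\ref{lem:balance}}
\label{app:balance}

For a light key $y$, let $f(y)$ be the number of doublings undergone by the nodes of
$T(y)$. We show by induction on time that, for any set $Z$ of proper descendants of
$y$, deleting the subtrees rooted in $Z$ leaves at least $2^{-|Z|-f(y)}w(y)$ nodes.

This holds initially, and a doubling changes neither side. Suppose $y$ beats $y'$
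under (R1), where $y$ and $y'$ have weights $w\ge w'$. Let $f'$ be the number of
doublings in the merged tree. If $y'\in Z$, at most $|Z|-1$ members of $Z$ lie in
the old tree of $y$. That tree alone retains at least
\[
   2^{-|Z|+1-f'}w\;\ge\;2^{-|Z|-f'}(w+w')
\]
nodes. If $y'\notin Z$, we add the bounds for the two old trees.

The tree of a key no longer changes once the key ceases to be light. So the bound
holds for every node $y$ of $T(x)$, with the last weight that $y$ had as a light
key. This weight is at least $|T(y)|$, which gives balance. The case $y=x$ and
$Z=\emptyset$ gives the bound on $|T(x)|$. \qed

\section{Proof of Lemma~\ref{lem:tokens}}
\label{app:tokens}

Fix a position $v$ of $\mathcal T$. On the way to $v$, a token starting on a key $x$
follows a route that depends on $v$ and $x$ only. Let $c_v(x)$ be the number of open
comparisons along the way that are won by the key holding the token at that time.
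Rules (R1) and (R3) give, by induction, for every light or heavy key $z$,
\begin{equation}\label{eq:routes}
   w(z)\;=\;\sum_{x:\ \text{the route from $x$ ends on $z$}}2^{c_v(x)} .
\end{equation}

\emph{Part (b).} Fix starting keys $x_1,\dots,x_k$ from which $v$ can be reached
without collision. An open comparison that involves a token is won by the holder of
exactly one token. Hence exactly $b(v)-\sum_ic_v(x_i)$ coins are tossed, and $v$ is
reached with probability
\begin{equation}\label{eq:likelihood}
   2^{-b(v)}\prod_{i=1}^k2^{c_v(x_i)} .
\end{equation}
Multiply by $n^{-k}$, sum over the starting keys, and use~\eqref{eq:routes}.

\emph{Part (a).} Let $\Prob_j$ refer to the same experiment without token $j$.
Suppose $v$ is reached without collision and token $j$ is on a light key $z$. All
holders of token $j$ so far were light, so their opponents held no tokens. Deleting
token $j$ turns its $c_v(x_j)$ open comparisons into coin tosses and affects no
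other comparison. Let $\mathcal R_v$ be the event that $v$ is reached without
collision, and let $\mathcal E$ be any event concerning the places of the other
tokens at $v$. By~\eqref{eq:routes} and~\eqref{eq:likelihood},
\begin{equation}\label{eq:delete}
   \Prob(\mathcal R_v,\ \mathcal E,\ \text{token $j$ on $z$})
   \;\le\;\frac{w(z)}n\,\Prob_j(\mathcal R_v,\ \mathcal E).
\end{equation}
A run can fail to be good in three ways.

First, two tokens may start on the same key. This has probability at most
$k^2/n\le k^2\delta$.

Second, the first collision may be a comparison between a light holder of some
token $j$ and the holder of another token $i$. Sum~\eqref{eq:delete} over the
positions where this can happen. The probability is at most $1/n$ times the expected
total weight, under $\Prob_j$, of the light opponents that the holder of token $i$
meets at positions reached without collision. While token $i$ is on light keys, each
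such meeting raises the weight of its holder by the weight of the opponent. The
holder's weight stays below $2\theta$, so these meetings contribute at most
$2\theta$. Once the holder is heavy, it wins at most $\beta$ times in the first phase,
by Lemma~\ref{lem:threat}(b), and a loss to a light key would be a collision. So it
meets at most $\beta+1$ light keys, each of weight less than $\theta$. Summing over
$i$ and $j$ bounds the probability of this case by $k^2(\beta+3)\delta$.

Third, the first phase may end without collision but with some token $j$ on a light
key. The light weight is then less than $12k\theta$. By~\eqref{eq:delete}, this has
probability at most $12k\delta$ for each~$j$.

The three bounds add up to $k^2\delta(\beta+16)$. \qed

\end{document}
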